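\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Onsager's conjecture without boundary hypotheses,\\ and a dissipative vortex cascade at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
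Huynh proved that weak Euler flows on compact manifolds with boundary conserve energy, given the interior regularity $\widehat B^{1/3}_{3,V}$ and a decay hypothesis on the energy flux near the boundary. We replace that hypothesis by a condition on the velocity alone, which is automatic when the regularity holds up to the boundary. We then show that these results are sharp, by constructing a steady hierarchy of vortex rows that exerts friction on a wall. It yields a bounded flow that is smooth in the interior and loses energy at the boundary. It also yields unforced dissipative flows in the endpoint space $L^\infty_tB^{1/3}_{3,\infty}$ on closed manifolds of every dimension $n\ge4$, and flows in that space on the flat $2$-torus which violate the local energy equality.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact, connected, smooth Riemannian manifold of dimension $n\ge2$, with smooth (possibly empty) boundary and outward unit normal $\nu$. On an open time interval $I$ we consider the incompressible Euler equation
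\begin{equation}\label{eq:Euler}
\partial_t\V+\Div(\V\otimes\V)=-\nabla\p,\qquad \Div\V=0,\qquad \langle\V,\nu\rangle|_{\partial M}=0 .
\end{equation}
Onsager's conjecture asserts that one third of a derivative is the threshold for conservation of the energy $\frac12\|\V(t)\|_{L^2}^2$.

Without boundary, conservation holds in the closure of the smooth fields in $B^{1/3}_{3,\infty}$ \cite{Eyi,CET,CCFS,IO}, and it fails for every smaller exponent \cite{Ise,GKN}. The space $B^{1/3}_{3,\infty}$ itself has remained open \cite[Question 3.7]{Dri}. Isett \cite{Ise2} approaches it with an unbounded loss, and there are examples with external forces \cite{CP}. The critical class $L^\infty\cap BV$ turned out to be conservative \cite{DI}.

With boundary, the first results needed regularity above $\frac13$ up to the wall \cite{BT}. Later ones combine interior regularity with a hypothesis near the wall that involves the pressure \cite{BTW,DN,BGSTW,DI}. On manifolds, Huynh treated the space $B^{1/3}_{3,1}$, where traces exist \cite{H1}, and then the interior space $\widehat B^{1/3}_{3,V}$ \cite{H2} under the \textbf{strip decay} hypothesis
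\begin{equation}\label{eq:strip}
\frac1r\int_I\int_{M_{[r/2,r]}}\Big|\Big(\frac{|\V|^2}{2}+\p\Big)\langle\V,\widetilde\nu\rangle\Big|\xrightarrow{r\downarrow0}0 .
\end{equation}
Here $M_{[r/2,r]}$ is the set where $\dist(\cdot,\partial M)\in[r/2,r]$, the sets $M_{<r}$ and $M_{>r}$ are defined likewise, and $\widetilde\nu$ is the geodesic extension of $\nu$. The pressure has been removed from such hypotheses when the velocity is continuous near a flat wall \cite{RRS}, or H\"older continuous near a curved one \cite{BBT}.

This leaves two questions about \cite{H2}: whether \eqref{eq:strip} is needed, and whether the endpoint $B^{1/3}_{3,\infty}$ can be allowed. We answer both.

\subsection{Main results}

A \textbf{weak solution} consists of $\V\in L^3(I\times M)$, orthogonal to all smooth gradients for a.e.\ $t$, and a distribution $\p$, such that the first equation of \eqref{eq:Euler} holds in distributions on $I\times\mathring M$. This includes the weak solutions of \cite{H2}. Embed $M$ in a Euclidean space, so that vectors at different points can be subtracted, and for $A\subset M$ put
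\[
S(r,A)=\int_I\int_A\fint_{B(x,r)}|\V(t,x)-\V(t,\tilde x)|^3\,d\tilde x\,dx\,dt .
\]
Our interior hypothesis is
\begin{equation}\label{eq:int}
S(r,M_{>r_0})=o(r)\quad\text{as }r\downarrow0,\text{ for every }r_0>0 .
\end{equation}
It holds for $\V\in L^3_t\widehat B^{1/3}_{3,V}$. Indeed, by \cite[Appendix A]{H2}, the heat flow of such a field satisfies $\|\V-e^{r^2\Delta}\V\|_{L^3}+r\|\nabla e^{r^2\Delta}\V\|_{L^3}=o(r^{1/3})$ on each $I\times M_{>r_0}$.

\begin{thm}\label{thm:main}
A weak solution satisfying \eqref{eq:int} has a.e.\ constant energy in each of the following cases.
\begin{enumerate}
\item[(i)] $\displaystyle\limsup_{r\downarrow0}\frac{S(r,M_{<r})}{r}<\infty$ \ and \ $\displaystyle\liminf_{r\downarrow0}\frac1r\int_I\int_{M_{<r}}|\langle\V,\widetilde\nu\rangle|^3=0$.
\item[(ii)] $\p\in L^{3/2}_{\rm loc}(I\times\mathring M)$, and \eqref{eq:strip} holds along some sequence of radii.
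\end{enumerate}
\end{thm}

Case (ii) contains the theorem of \cite{H2} and comes at no extra cost. The new case is (i), which assumes nothing about the pressure. Its first condition holds, for instance, if $I$ is bounded and $\V$ is bounded near $\partial M$.

\begin{cor}\label{cor:global}
Every weak solution with $S(r,M)=o(r)$ has a.e.\ constant energy.
\end{cor}

Thus no boundary hypothesis is needed in $L^3_t\underline B^{1/3}_{3,\rm VMO}(M)$. This class contains $L^3_tB^{1/3}_{3,q}(M)$ for every $q<\infty$. Its members need not have traces, and they need not satisfy \eqref{eq:strip} (Remark \ref{rem:example}).

To state the converse results, define the \textbf{energy defect} \cite{DR} by
\[
\mathcal D=-\partial_t\frac{|\V|^2}{2}-\Div\Big(\Big(\frac{|\V|^2}{2}+\p\Big)\V\Big).
\]

\begin{thm}\label{thm:sharp}
Let $I=(-\frac12,\frac12)$. In each case below there are a hypersurface $\Sigma\subset M$ and a weak solution $(\V,\p)$ which is bounded, smooth off $\Sigma$, and satisfies $|\nabla\V|\lesssim1/\dist(\cdot,\Sigma)$. In particular $\V\in L^\infty_tB^{1/q}_{q,\infty}(M)$ for all $1<q<\infty$.
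\begin{enumerate}
\item[(a)] For $n\ge4$, $M$ is $\T^{n-1}\times[0,L]$ with a smooth metric, $\Sigma=\partial M$, and the energy is strictly decreasing.
\item[(b)] For $n\ge4$, $M$ is an $n$-torus with a smooth metric, $\mathcal D$ is a positive multiple of the surface measure on $\Sigma$, and the energy is strictly decreasing.
\item[(c)] $M$ is a flat square $2$-torus, $\Sigma$ consists of two circles, and $\mathcal D$ is a nonzero multiple of the difference of their length measures.
\end{enumerate}
In (a) and (b) the metric is flat near $\Sigma$, and it can be taken arbitrarily close in $C^\infty$ to a fixed flat metric.
\end{thm}

By (a), the theorem of \cite{H2} is false without \eqref{eq:strip}, even for bounded flows that are smooth in the interior. The same example shows that the $\liminf$ in Theorem \ref{thm:main}(i) cannot merely be finite, and that $o(r)$ in Corollary \ref{cor:global} cannot be relaxed to $O(r)$. By (b), the results of \cite{IO,H2} do not extend to $B^{1/3}_{3,\infty}$, even without boundary and under the local energy inequality. As far as we know, (b) and (c) are the first unforced Euler flows of critical regularity with $\mathcal D\ne0$.

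We should be clear about what is not proved. Our examples lose \emph{total} energy only in the presence of curvature and for $n\ge4$. In (c) the total energy is constant, so the question of total energy on the flat torus stays open, as does the H\"older endpoint $C^{1/3}$. Also, the flow in (a) exerts a tangential stress on the wall. The definition used here and in \cite{H2} permits this, but a definition with all tangent test fields would not.

\subsection{Outline of the paper}

Section \ref{sec:Onsager} proves Theorem \ref{thm:main}, and then deduces Theorem \ref{thm:sharp} from the existence of one steady planar flow. Appendix \ref{sec:local} contains two local elliptic lemmas. The steady flow is constructed in Appendix \ref{sec:cascade}, by a fixed point argument and without convex integration.

Several ingredients are borrowed. Reflection at the wall is used in \cite{RRS}, our divergence-free boundary corrector is of Kato's type \cite{Kato}, and Lemma \ref{lem:rel} is a variable-coefficient form of an identity in \cite{DDII}. Wall friction for weak Euler flows was studied in \cite{QE}, where it is shown to vanish if $\V$ and $\p$ are bounded near the wall and the normal velocity tends to zero uniformly. Warped products were used to create forces in \cite{Tao}. Desingularizing point vortices is classical; see \cite{SV}. The geometry of our flow resembles the branching flows of \cite{TD}, which do not solve the Euler equation.

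\section{Common notation}

\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, with $C$ independent of the scales under discussion.
\item $\fint$ is an average, $B_r=B(0,r)$, and $\T=\R/2\pi\Z$.
\item In a chart, $f_\ell$ is the spatial convolution of $f$ with a standard radial mollifier supported in $B_\ell$.
\item $\chi\in C_c^\infty([0,1))$ is a fixed cutoff equal to $1$ near $0$.
\item $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty(\T)$.
\end{itemize}

\section{Onsager's conjecture}\label{sec:Onsager}

\subsection{Preliminaries}

Near $\partial M$, write the volume form in geodesic normal coordinates as $J\,ds\,d\sigma$, where $s=\dist(\cdot,\partial M)$ and $\sigma$ is the volume of $\partial M$. Put $y=\int_0^sJ\,ds$. Together with coordinates $x'$ on $\partial M$ in which $d\sigma=dx'$, this gives boundary charts $x=(x',y)$ with $\det g=1$, and with $g_{an}=0$ on $\{y=0\}$ for $a<n$. We also use interior charts with $\det g=1$.

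Let $u$ denote the components of $\V$. In a boundary chart $u^n=-\langle\V,\widetilde\nu\rangle+O(y|\V|)$. We extend $u$, $g$ and the pressure to $y<0$ by pulling back under $y\mapsto-y$. Then $g$ is Lipschitz, $u^n$ is odd, and $\partial_ju^j=0$ in the whole doubled chart. Away from $\{y=0\}$ the equation reads
\begin{equation}\label{eq:chart}
\partial_tu^i+\partial_j(u^iu^j)+g^{ij}\partial_j\p=-\Gamma^i_{jk}u^ju^k ,
\end{equation}
with bounded Christoffel symbols $\Gamma$.

In a boundary chart, define
\[
[f]_{q,r}=\Big(\frac1r\int_I\int_{|y|<r}|f|^q\Big)^{1/q},\qquad
\osc_q(f,\ell)(t,x')=\Big(\fint_{B((x',0),\ell)}|f-\bar f|^q\Big)^{1/q},
\]
where $\bar f$ is the mean over the ball. The variable $x'$ ranges over a compact set, which we enlarge slightly when needed. By Fubini, $[f-f_\ell]_{q,\ell}\lesssim\|\osc_q(f,3\ell)\|_{L^q_{t,x'}}$. Put
\[
\Omega(\ell)=\|\osc_3(u,\ell)\|_{L^3_{t,x'}},\qquad R_\ell=(u\otimes u)_\ell-u_\ell\otimes u_\ell .
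\]

\begin{lem}\label{lem:osc}
For small $\ell$ we have $\Omega(\ell)^3\lesssim\ell^{-1}S(C\ell,M_{<C\ell})+\ell^2\|\V\|_{L^3}^3$ and $[u^n]_{3,\ell}\lesssim\Omega(2\ell)$. If $\Omega$ is bounded near $0$, then for $r\le\ell$
\begin{equation}\label{eq:moll}
\begin{gathered}
[u-u_\ell]_{3,r}\lesssim(\ell/r)^{1/3},\qquad [u_\ell-u_{2\ell}]_{3,r}\lesssim1,\qquad [u^n_\ell]_{3,r}\lesssim r/\ell,\\
[\nabla u_\ell]_{3,r}+[\nabla R_\ell]_{3/2,r}\lesssim1/\ell .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
The oscillation on half-balls $B^+$ is controlled by $S$, and the term $\ell^2\|\V\|^3_{L^3}$ accounts for the passage to components. To pass to full balls we must bound the mean of $u^n$ on $B^+$. Take $\phi$ supported in the ball, with $|\nabla\phi|\lesssim1$ and $\int_{y=0}\phi=\ell^n$. Since $\int_{B^+}u\cdot\nabla\phi=0$, we get
\[
\Big|\fint_{B^+}u^n\Big|\lesssim\fint_{B^+}\Big|u-\fint_{B^+}u\Big| .
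\]
This proves the first bound. The second holds because $u^n$ has mean zero on full balls.

For $|y|<\ell$ we have the pointwise bound
\[
|u_\ell-u_{2\ell}|+\ell|\nabla u_\ell|+(\ell|\nabla R_\ell|)^{1/2}\lesssim\osc_3(u,3\ell),
\]
as the left side is unchanged when a constant is added to $u$. Moreover $u_\ell^n$ vanishes at $y=0$, and $[f]_{q,r}\le(\ell/r)^{1/q}[f]_{q,\ell}$. This gives \eqref{eq:moll}.
\end{proof}

Under hypothesis (i), therefore, $\Omega$ is bounded near $0$, and $[u^n]_{3,r_j}\to0$ in all boundary charts along one sequence $r_j\downarrow0$.

\subsection{Wall friction and the pressure}

\begin{lem}\label{lem:friction}
Assume (i). Then $\p$ can be changed, without changing $\nabla\p$, so that $\p\in L^{3/2}(I\times M)$ and
\begin{equation}\label{eq:weak}
\int_I\int_M\langle\V,\partial_t\varphi\rangle+\langle\V\otimes\V,\nabla\varphi\rangle+\p\Div\varphi=0
\end{equation}
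for all smooth $\varphi$ that are tangent to $\partial M$ and compactly supported in time. In particular, \eqref{eq:chart} holds across $\{y=0\}$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $k\in C_c^\infty([0,1))$, and let $\varphi$ be smooth and compactly supported in $I$ times a boundary chart. We claim that
\begin{equation}\label{eq:friction}
\mathcal J_r(u,\langle u,\varphi\rangle)\to0\ \text{ along }r=r_j,\qquad\text{where }\ \mathcal J_r(v,F)=\frac1r\int_I\int_{y>0}k(y/r)\,v^nF .
\end{equation}
Let $K(s)=-\int_s^\infty k$. If $v$ is divergence-free and tangent, then
\[
\mathcal J_r(v,F)=-\iint_{y>0}K(y/r)\,v\cdot\nabla F .
\]
Fix $\lambda\ge1$ and put $\ell_a=2^a\lambda r$ for $0\le a\le A$, where $\ell_A$ is comparable to a fixed small scale. Split
\[
\langle u,\varphi\rangle=\langle u-u_{\ell_0},\varphi\rangle+\sum_{a<A}F_a+\langle u_{\ell_A},\varphi\rangle,\qquad F_a=\langle u_{\ell_a}-u_{\ell_{a+1}},\varphi\rangle .
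\]
By \eqref{eq:moll}, the first term contributes $O(\lambda^{1/3}[u^n]_{3,r})$. After integration by parts, the last term contributes $O(\|u\|_{L^3(|y|<r)})$. For the others,
\[
|\mathcal J_r(u_{\ell_a},F_a)|\lesssim\frac r{\ell_a},\qquad
|\mathcal J_r(u-u_{\ell_a},F_a)|\lesssim r\,[u-u_{\ell_a}]_{3,r}[\nabla F_a]_{3,r}\lesssim\Big(\frac r{\ell_a}\Big)^{2/3}.
\]
These sum to $O(\lambda^{-2/3})$. Letting $r=r_j\to0$ and then $\lambda\to\infty$ proves \eqref{eq:friction}.

\emph{Step 2.} Let $\varphi$ be tangent and divergence-free. In the collar write $\varphi=\varphi'+\varphi^n\partial_y$, and put
\[
\psi=\int_0^y\varphi'\,dy,\qquad b_r=\partial_y\big(\chi(y/r)\psi\big)-\chi(y/r)(\Div_{\partial M}\psi)\,\partial_y .
\]
Then $b_r$ is divergence-free, supported in $\{y<r\}$, and equal to $\varphi$ near $\partial M$. So \eqref{eq:weak} holds for $\varphi-b_r$, with no pressure term. We have $\partial_yb_r=r^{-1}k(y/r)\varphi+O(1)$ with $k=(s\chi)''$, while $b_r$ and its other first derivatives are bounded. By \eqref{eq:friction} and a partition of unity, \eqref{eq:weak} holds for $\varphi$.

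\emph{Step 3.} For $f\in L^3(I\times M)$, solve $\Delta\phi=f-\fint_Mf$ with $\partial_\nu\phi=0$. By the $W^{2,3}$ estimate for the Neumann problem, the formula $\iint\p_*f=-\iint\langle\V\otimes\V,\nabla^2\phi\rangle$ defines some $\p_*\in L^{3/2}$. Any tangent $\varphi$ is the sum of a tangent divergence-free field and such a $\nabla\phi$, with $f=\Div\varphi$. Since $\V$ is orthogonal to gradients, \eqref{eq:weak} holds with $\p_*$. In particular $\nabla\p_*=\nabla\p$.

Finally, only the reflection-invariant part of a test field on the doubled chart contributes to \eqref{eq:chart}, and that part is tangent to $\{y=0\}$.
\end{proof}

With this pressure, Lemma \ref{lem:pressure} in Appendix \ref{sec:local} gives
\begin{equation}\label{eq:posc}
[\p-\p_\ell]_{3/2,r}\lesssim(\ell/r)^{2/3}\qquad(r\le\ell).
\end{equation}

\subsection{Proof of Onsager's conjecture}

\begin{lem}[Relative energy]\label{lem:rel}
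Suppose \eqref{eq:chart} holds in an interior or doubled chart, with $\p\in L^{3/2}$. Put $v=u_\ell$, $u'=u-v$, $p'=\p-\p_\ell$ and $e'=\frac12g(u',u')$. Let $\Lambda\in L^{3/2}$ be the spatial maximal function of $|u|^2+|\p|$. Then
\begin{equation}\label{eq:rel}
\mathcal D=-\partial_te'-\Div(e'u+p'u')+g\big(u',\Div R_\ell-u'\cdot\nabla v\big)+O(|u'|\Lambda).
\end{equation}
\end{lem}

\begin{proof}
Since $g^{-1}$ is Lipschitz, mollifying \eqref{eq:chart} gives
\[
\partial_tv+v\cdot\nabla v+g^{-1}\nabla\p_\ell=-\Div R_\ell+O(\Lambda).
\]
With $e=\frac12g(u,u)$ we have $e'-e=\frac12g(v,v)-g(u,v)$. The product rule applies to this expression, because $v$ is smooth in $x$ and $\partial_tv\in L^{3/2}_tC^\infty_x$. Using \eqref{eq:chart} and $\Div u=\Div v=0$, we get
\begin{multline*}
\partial_t(e'-e)+\Div\big((e'-e)u-\p v-\p_\ell u'\big)\\
=-g\big(u',\partial_tv+u\cdot\nabla v+g^{-1}\nabla\p_\ell\big)+g(v,\Gamma(u,u))+(u^j\partial_jg)(v,\tfrac12v-u).
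\end{multline*}
The last two terms cancel when $v=u$, so their sum is $O(|u'|\Lambda)$. The left side equals $\partial_te'+\Div(e'u+p'u')+\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In both cases $\p\in L^{3/2}_{\rm loc}$. In an interior chart, \eqref{eq:int} gives
\[
\|u'\|_{L^3}+\ell\|\nabla v\|_{L^3}+(\ell\|\nabla R_\ell\|_{L^{3/2}})^{1/2}=o(\ell^{1/3}).
\]
Letting $\ell\downarrow0$ in \eqref{eq:rel} shows that $\mathcal D=0$ in $I\times\mathring M$. In case (ii), test this with $\eta(t)$ times a cutoff in $\dist(\cdot,\partial M)$ that rises from $0$ to $1$ across $M_{[r/2,r]}$. This gives $\int_I\eta'\|\V\|_{L^2}^2=0$ for all $\eta\in C_c^\infty(I)$.

In case (i), let $\vartheta$ be smooth and compactly supported in $I$ times a boundary chart, and extend it evenly. The distribution $\mathcal D$ acts on Lipschitz functions and vanishes off $\{y=0\}$, so
\[
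\langle\mathcal D,\vartheta\rangle=\langle\mathcal D,\vartheta\chi(|y|/r)\rangle .
\]
Apply \eqref{eq:rel} with $\ell=\lambda r$. The terms in which the derivative falls on $\vartheta$, and the error term, are dominated by a fixed integrable function restricted to $\{|y|<r\}$. So they are $o(1)$ as $r\downarrow0$. By \eqref{eq:moll} and \eqref{eq:posc},
\begin{align*}
|\langle\mathcal D,\vartheta\rangle|&\lesssim[u']_{3,r}^2[u^n]_{3,r}+[p']_{3/2,r}[u^n-v^n]_{3,r}
+r[u']_{3,r}[\nabla R_\ell]_{3/2,r}+r[u']_{3,r}^2[\nabla v]_{3,r}+o(1)\\
&\lesssim\lambda^{2/3}[u^n]_{3,r}+\lambda^{-1/3}+o(1).
\end{align*}
Let $r=r_j\to0$ and then $\lambda\to\infty$. We find $\langle\mathcal D,\vartheta\rangle=0$. Summing over a partition of unity gives $\int_I\eta'\|\V\|_{L^2}^2=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
By Lemma \ref{lem:osc}, $\Omega(\ell)\to0$, and hence $[u^n]_{3,\ell}\to0$. So (i) holds.
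\end{proof}

\begin{rem}
In case (i), hypothesis \eqref{eq:int} was used only to get $\mathcal D=0$ in the interior. For bounded solutions in $L^1_tBV$ on a smooth bounded Euclidean domain, this identity is proved in \cite{DI}, and (i) follows locally in time from the $BV$ trace theorem. So these solutions conserve energy without the bound on the pressure assumed in \cite{DI}, where Lipschitz domains are also allowed.
\end{rem}

\begin{rem}\label{rem:example}
In the flat channel $\T\times[0,1]$, take a shear flow with speed $\sum_{j\le k}j^{-1/2}$ on the layer $\frac58\le2^ky\le\frac78$, for each $k\ge1$, and with slope $O(2^kk^{-1/2})$ between layers. In the $k$-th layer, let it carry $2^k$ disjoint compactly supported radial vortices of radius $2^{-k-4}$ and speed $k^{-1/2}$. This is an exact solution with $|\nabla\V|\lesssim y^{-1}|\log y|^{-1/2}$ near $y=0$. So $S(r,M)=o(r)$ for bounded $I$. But the quantity in \eqref{eq:strip} is comparable to $k^{1/2}$ at $r=2^{-k}$.
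\end{rem}

\subsection{Failure at the endpoint}

We borrow the following result from Appendix \ref{sec:cascade}.

\begin{thm}[Steady flow with wall friction]\label{thm:block}
There are $L\in2\pi\mathbb N$, $\tau>0$ and a sequence $h_k\downarrow0$ such that, for each sign $\pm$, there are smooth bounded $U,P,\kappa$ on $\T\times(0,L)$ with the following properties.
\begin{enumerate}
\item $\Div U=0$, \ $U\cdot\nabla U+\nabla P=\kappa^2e_1$, \ $U\cdot\nabla\kappa=0$, \ and \ $|\nabla U|\lesssim1/\min(y,L-y)$.
\item On the circles $y=h_k$ and $y=L-h_k$ we have $P=-\frac12|U|^2$. As $k\to\infty$, $U_2\rightharpoonup0$ and $U_2^2+P\rightharpoonup-\frac12$ on both families of circles. Moreover $U_1U_2\rightharpoonup-\tau$ on the lower circles and $U_1U_2\rightharpoonup\pm\tau$ on the upper ones.
\item For the sign $+$, $\kappa$ is supported in $B((0,L/2),\frac14)$ and $\int\kappa^2=4\pi\tau$. For the sign $-$, $\kappa=0$.
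\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
A Galilean boost $u=U(x-ct,y)+ce_1$, $p=P(x-ct,y)$ does not change the limits of the mass flux $u_2$ and of the momentum fluxes $u_1u_2$ and $u_2^2+p$. Since $P+\frac12|U|^2=0$ on the circles, the energy flux there is
\begin{equation}\label{eq:flux}
\big(\tfrac12|u|^2+p\big)u_2=cU_1U_2+\tfrac12c^2U_2 .
\end{equation}
Each distributional identity below follows by integrating by parts between the circles and letting $k\to\infty$.

(c) Use the sign $-$. Place a copy with $c=1$ on $0<y<L$ and a copy with $c=-1$ on $L<y<2L$, and identify $y=0$ with $y=2L$. The mass and momentum fluxes match across both interfaces, so this is a weak solution. It is $2L$-periodic in both variables. By \eqref{eq:flux}, $\mathcal D=2\tau(\delta_{y=0}-\delta_{y=L})$.

(a) Use the sign $+$ and $c=1$. Let $b_0\in C_c^\infty(\T\times(0,L))$ equal $-2x$ on $B((0,L/2),1)$, and put $b=1+\eta b_0$ for a small $\eta>0$. Define
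\[
g=dx^2+dy^2+b^{-1}d\phi_1^2+b\,d\phi_2^2+\sum_{a=3}^{n-2}d\phi_a^2,\qquad
\V=u+bK\,\partial_{\phi_1},\qquad \p=p,
\]
where $K=\eta^{-1/2}\kappa(x-t,y)$. The volume form is the flat one. For such fields the Euler equation reduces to
\[
\Div u=0,\qquad(\partial_t+u\cdot\nabla)K=0,\qquad \partial_tu+u\cdot\nabla u+\nabla p=-\tfrac12K^2\nabla b .
\]
For $|t|<\frac12$ the last right side equals $\kappa(x-t,y)^2e_1$, so all three equations hold. Since $u_2\rightharpoonup0$, the field $\V$ is orthogonal to all gradients. Finally $|\V|^2=|u|^2+bK^2$, so the energy equals a constant minus $(2\pi)^{n-2}4\pi\tau t$.

This field lies in $L^3_t\widehat B^{1/3}_{3,V}$. Indeed, it is the sum of a smooth compactly supported field and a bounded field supported near $\partial M$. The heat flow of the first is bounded in $W^{1,3}$. That of the second is negligible in the interior, by the off-diagonal decay proved in \cite{H2}.

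(b) On $L<y<2L$, place the image of the metric and the flow of (a) under $(x,y)\mapsto(-x,y+L)$, and identify $y=0$ with $y=2L$. The reflection reverses $u_1u_2$ and preserves the other fluxes. So $u_1u_2$ tends to $\tau$ from both sides of $y=L$, and to $-\tau$ from both sides of $y=0$. Hence we have a weak solution on the closed manifold. By \eqref{eq:flux}, each interface absorbs the energy flux $\tau$ from each side, so $\mathcal D$ is $2\tau$ times the surface measure on $\Sigma$.

In all cases, the pointwise bounds give
\[
\|\V(t,\cdot+h)-\V(t)\|_{L^q}^q\lesssim|h|+\int_{|h|}^\infty(|h|/s)^q\,ds\lesssim|h| .\qedhere
\]
\end{proof}

\appendix

\section{Local analysis}\label{sec:local}

\begin{lem}\label{lem:pressure}
Suppose \eqref{eq:chart} holds in a doubled chart, $\p\in L^{3/2}$, and $\Omega$ is bounded near $0$. Then $\Theta(\ell)=\|\osc_{3/2}(\p,\ell)\|_{L^{3/2}_{t,x'}}$ is bounded near $0$. In particular \eqref{eq:posc} holds.
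\end{lem}

\begin{proof}
Let $B$ be a ball of radius $\ell$ with center $x_0\in\{y=0\}$, and let $\bar u$ be the mean of $u$ on $B$. Taking the divergence of \eqref{eq:chart} gives, for a.e.\ $t$,
\[
g^{ij}(x_0)\partial_i\partial_j\p=-\partial_i\partial_j\big[(u-\bar u)^i(u-\bar u)^j+(g^{ij}-g^{ij}(x_0))\p\big]+\Div F,\qquad|F|\lesssim|u|^2+|\p| .
\]
Restrict the bracket and $F$ to $B$, and solve this constant-coefficient equation with the Newtonian potential. Then $\p=p_1+p_2$ on $B$, where $p_2$ is harmonic for $g(x_0)$ and, by the Calder\'on--Zygmund inequality,
\[
\Big(\fint_B|p_1|^{3/2}\Big)^{2/3}\lesssim\osc_3(u,\ell)^2+\ell\Big(\fint_B|u|^3+|\p|^{3/2}\Big)^{2/3}.
\]
Apply the interior gradient estimate to $p_2$, and take norms in $(t,x')$. For $0<\alpha<\frac12$ this gives
\[
\Theta(\alpha\ell)\le C\alpha\,\Theta(\ell)+C_\alpha\big(\Omega(\ell)^2+\ell^{1/3}\big).
\]
Choose $\alpha$ with $C\alpha\le\frac12$ and iterate.
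\end{proof}

Next we construct vortex cores. Write $X=X_1+iX_2$ and $\partial=\frac12(\partial_1-i\partial_2)$. The field $U=\nabla^\perp\Psi=(-\partial_2\Psi,\partial_1\Psi)$ has \textbf{complex velocity} $w=U_1-iU_2=-2i\partial\Psi$.

Fix a smooth radial function $V$ on $\R^2$, with $V'(r)>0$ for $r>0$, $V=\log r$ for $r\ge1$, and $V-r^2$ constant near $0$. Then $\Delta V=f(V)$ for a smooth $f$ that vanishes on $[0,\infty)$ and is constant on $(-\infty,s_*]$, for some $s_*\in(V(0),0)$. Fix a smooth nonincreasing $\kappa_*\ge0$ with $\kappa_*(V(0))>0$ and $\kappa_*=0$ on $[s_*,\infty)$. Put $f_*=-(\kappa_*^2)'\ge0$.

\begin{lem}[Vortex core]\label{lem:core}
For every harmonic $h$ on $B_4$ with $\sup|h|$ small, there are $a\in\R^3$ and a smooth $\Psi$ on $B_4$, bounded in $C^2(B_3)$ uniformly in $h$, such that
\begin{gather*}
\Delta\Psi=f(\Psi)+f_*(\Psi)(a_0+a_1X_1+a_2X_2),\\
\Psi>0\quad\text{and}\quad2\partial\Psi=\frac1X+2\partial h+\sum_{l\ge3}\frac{\Phi_l(h)}{X^l}\qquad\text{for }|X|\ge2 .
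\end{gather*}
The solution is equivariant under $O(2)$. Each $\Phi_l$ vanishes at $h=0$ and is Lipschitz for the sup norm, with constant $C2^l$.

The field $U=\nabla^\perp\Psi$ solves $U\cdot\nabla U+\nabla P=-\kappa_*(\Psi)^2(a_1,a_2)$, with $P=-\frac12|U|^2$ for $|X|\ge2$. Moreover $(a_1,a_2)=0$ if and only if $\oint_{|X|=3}w^2\,dX=0$.
\end{lem}

\begin{proof}
Let $Y=\{\omega\in C(\overline{B_2}):\int\omega=\int X\omega=0\}$, and let $G\omega=O(|X|^{-2})$ be the Newtonian potential of $\omega\in Y$. We seek $\Psi=V+h+G\omega$ with
\[
\omega=f(\Psi)-f(V)+f_*(\Psi)\,a\cdot(1,X_1,X_2)\quad\text{on }\overline{B_2}.
\]
At $h=0$, the linearization in $(\omega,a)\in Y\times\R^3$ is Fredholm of index $0$. An element of its kernel gives $\phi=G\omega$ with
\[
\Delta\phi-f'(V)\phi=f_*(V)\,a\cdot(1,X_1,X_2)\quad\text{on }\R^2 .
\]
The homogeneous equation is solved by $\partial_1V$ and $\partial_2V$, and by a radial function of at most logarithmic growth that equals $1$ on $\{V\le s_*\}$. Testing with these three gives $a=0$. The angular modes $0,\pm1$ of $\phi$ vanish for $r>1$ by the decay of $\phi$, hence everywhere. Since $V'>0$ solves the equation of mode $1$, a mode $\phi_l$ with $|l|\ge2$ satisfies
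\[
0=\int|\nabla\phi_l|^2+f'(V)|\phi_l|^2\ge(l^2-1)\int r^{-2}|\phi_l|^2 .
\]
So the kernel is trivial. The implicit function theorem gives a locally unique solution $(\omega,a)$, which is Lipschitz in $h$. As $\Psi>0$ for $|X|\ge\frac32$, the function $\omega$ vanishes there. Elliptic regularity gives smoothness, and $\Phi_l=\frac1{2\pi}\int X^{l-1}\omega$.

Since $U\cdot\nabla U=\frac12\nabla|U|^2-\Delta\Psi\,\nabla\Psi$, the momentum equation holds with
\[
P=-\tfrac12|U|^2-\int_\Psi^\infty f-\kappa_*(\Psi)^2\,a\cdot(1,X_1,X_2).
\]
Integrating it over $B_3$ shows that $(a_1-ia_2)\int\kappa_*(\Psi)^2$ is a nonzero multiple of $\oint w^2\,dX$ (the Blasius formula).
\end{proof}

\section{Construction of the vortex cascade}\label{sec:cascade}

We prove Theorem \ref{thm:block}. Let $N$ be a large odd integer. In this section $C$ and the constants in $O(\cdot)$ are absolute. Put
\[
y_k=\pi N^{2-k},\quad s_k=(-1)^k,\quad\eps=e^{-\pi N(N-1)},\quad\rho=N^3\eps,\quad\delta=\eps^2,\quad\theta_0=N^{-9},\quad L=2y_0 .
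\]

Row $k\ge0$ will consist of $N^k$ vortices of sign $s_k$ near the height $y_k$. Between rows the flow is irrotational and close to $\pm e_1$, and the stress is encoded by the holomorphic function $w^2$. The forces on the vortices have to vanish. Small displacements take care of short waves of force, but their effect degenerates for long waves. We therefore also vary the circulations, for two purposes. Each row screens the long waves that reach it from above. It also emits a wave with the period of the previous row, whose interference with that row prescribes the long-wave stress between the two.

When working at row $k$ we write, for $z=x+iy$ and a frequency $m\in\Z$,
\[
Z=N^k(z-iy_k),\qquad\theta=m/N^k .
\]
Then $e^{im(z-iy_k)}=e^{i\theta Z}$ and $e^{-|m|(y_k-y_{k+1})}=\eps^{|\theta|}$.

\subsection{Norms}

For $a:\Z\to\mathbb C$, define
\[
\|a\|_k=\max\Big(\|a\|_{\ell^2},\ \max_{1\le d<k}N^{20d}\,\|a\,\one_{N^{k-d}\nmid m}\|_{\ell^2}\Big).
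\]
This norm is monotone in $|a|$. It is invariant under $m\mapsto-m$ and, for $k\ge1$, under shifts by multiples of $N^{k-1}$. Directly from the definition,
\begin{equation}\label{eq:levels}
\|a\|_k\le\|a\|_{k+1}\le N^{20}\|a\|_k,\qquad
\|a\|_k\le N^{-20}\|a\|_{k+1}\ \text{ if $a$ is supported in }0<|m|<N^k .
\end{equation}
If $a$ is supported on $N^k$ consecutive integers, then sorting them by divisibility and using Cauchy--Schwarz gives $\|a\|_{\ell^1}\le2N^{1/2}\|a\|_k$. If $N^{k-d}$ does not divide a sum, then it fails to divide one of the summands. So
\begin{equation}\label{eq:conv}
\|a*a'\|_k\le\|a\|_{\ell^1}\|a'\|_k+\|a\|_k\|a'\|_{\ell^1}.
\end{equation}

For an $N^k$-periodic sequence $b=(b_j)$, put $\hat b(m)=N^{-k}\sum_{j\bmod N^k}b_je^{-2\pi ij\theta}$ and $\|b\|_k=\|\hat b\,\one_{|\theta|<1/2}\|_k$. The bounds above give
\begin{equation}\label{eq:alg}
\sup_j|b_j|\le N\|b\|_k,\qquad\|bb'\|_k\le N\|b\|_k\|b'\|_k .
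\end{equation}
Summing over unit intervals of $\theta$ gives
\begin{equation}\label{eq:alias}
\|e^{-|\theta|}\hat b\|_k\le C\|b\|_k,\qquad\Big\|\Big(\sum_ma(m)e^{2\pi ij\theta}\Big)_j\Big\|_k\le C\|e^{|\theta|}a\|_k .
\end{equation}
Let $|\cdot|_2$ be the normalized $\ell^2$ norm over a period, and let $\Pi_d$ be the orthogonal projection onto $N^d$-periodic sequences, which is an average of shifts. By Parseval,
\begin{equation}\label{eq:pars}
\|b\|_k=\max\Big(|b|_2,\ \max_{1\le d<k}N^{20d}|b-\Pi_db|_2\Big).
\end{equation}

\subsection{Rows and waves}

The data of row $k$ are $N^k$-periodic sequences: a real $\gamma$ (circulations) and a complex $\zeta$ (displacements), both of mean zero, and complex $\beta^l$ for $l\ge3$ (multipoles). We suppress the index $k$ on these. For $k=0$ we thus have $\gamma=\zeta=0$. Let $\mathcal K$ be the set of data for all rows such that
\[
\|\gamma\|_k,\ \|\zeta\|_k\le\rho,\qquad
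\|\hat\gamma\one_{|\theta|<\theta_0}\|_k,\ \|\hat\zeta\one_{|\theta|<\theta_0}\|_k\le N^2\rho^2,\qquad
\|\beta^l\|_k\le\delta^{l/2}.
\]
In row $0$ we also require that each $\beta^l$ be real (for the sign $+$), or that $\beta^l=0$ for even $l$ (for the sign $-$). The set $\mathcal K$ is convex, and compact in the product topology. All estimates below are uniform on $\mathcal K$.

With $Z_j=2\pi j+\zeta_j$, define the complex velocity of row $k$, using symmetric summation:
\[
w_k=\sum_{j\in\Z}S_j(Z-Z_j),\qquad S_j(\xi)=-2is_k\Big(\frac{1+\gamma_j}{\xi}+\sum_{l\ge3}\frac{\beta^l_j}{\xi^l}\Big).
\]
The symbol $\Res$ will mean $\frac1{2\pi i}\oint$ over $|Z-Z_j|=1$. By the residue theorem,
\begin{equation}\label{eq:rowwaves}
w_k=-s_k-2s_k\sum_{m>0}\mu_k(m)e^{i\theta Z}\ \text{ above the row},\qquad
w_k=s_k+2s_k\sum_{m<0}\mu_k(m)e^{i\theta Z}\ \text{ below it},
\end{equation}
where
\[
\mu_k(m)=N^{-k}\sum_{j\bmod N^k}e^{-i\theta Z_j}\Big(1+\gamma_j+\sum_{l\ge3}\beta_j^l\frac{(-i\theta)^{l-1}}{(l-1)!}\Big).
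\]
Expand $e^{-i\theta\zeta_j}$ in powers, and use \eqref{eq:alg}, \eqref{eq:alias} and $|\theta|^p/p!\le e^{|\theta|}$. Every nonlinear or multipole term carries a factor $\theta$, so
\begin{equation}\label{eq:mu}
\mu_k=\one_{\theta\in\Z}+\nu_k,\qquad\nu_k=\hat\gamma-i\theta\hat\zeta+\theta r_k,\qquad
\|e^{-2|\theta|}(1+|\theta|)r_k\|_k\le CN\rho^2 .
\end{equation}
In particular $\|e^{-2|\theta|}\nu_k\|_k\le C\rho$.

The full complex velocity will be
\begin{equation}\label{eq:w}
w=w_0+w^*+\widetilde w,\qquad w^*=\sum_{k\ge1}(w_k+s_k),
\end{equation}
where $\widetilde w(z)=-\overline{w^*(\bar z+iL)}$ for the sign $+$, and $\widetilde w(z)=-w^*(iL-z)$ for the sign $-$. The function $w_0$ is invariant under the same reflection.

At row $k$ the other rows produce an ascending wave ($m>0$) and a descending wave ($m<0$). We define these with cutoffs, which will be inactive at the fixed point:
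\begin{align*}
A_k(m)&=-2\sum_{k'>k}s_{k'}\mu_{k'}(m)\,e^{-m(y_k-y_{k'})}\,\one_{m\ge\theta_0N^{k'}},\\
D_{k+1}(m)&=\eps^{|\theta|}\,\big(D_k(m)+2s_k\mu_k(m)\big)\,\one_{\theta\le-1/(2N)}\qquad(\theta=m/N^k).
\end{align*}
The recursion starts from $D_0(m)=-\overline{A_0(-m)}$ for the sign $+$, and from $D_0(m)=-A_0(-m)$ for the sign $-$.

\begin{lem}\label{lem:waves}
We have $\|e^{6|\theta|}A_k\|_k\le CN^{-20}\rho$. For $k\ge1$, $D_k$ vanishes on $|\theta|<1/(2N^2)$, and
\[
D_k=2s_{k-1}\eps\,\one_{m=-N^{k-1}}+D_k',\qquad\|e^{6|\theta|}D_k'\|_k\le e^{-N}\eps,\qquad\|e^{6|\theta|}D_k'\one_{|\theta|\ge1/2}\|_k\le\eps^3 .
\]
\end{lem}

\begin{proof}
Consider the term $k'=k+p$ of $A_k$, in which $e^{-m(y_k-y_{k'})}\le\eps^\theta$. The part $\one_{N^{k'}\mid m}$ of $\mu_{k'}$ contributes $O((e^6\eps)^{N^p})$. On $\theta<1$, the part $\nu_{k'}$ contributes $O(N^{-20p}\rho)$ by \eqref{eq:levels}. On $\theta\ge1$, it contributes $O(\rho\,(e^8\eps)^{\max(1,\theta_0N^p)})$. Summing over $p\ge1$ gives the first bound. In particular $\|D_0\|_0\le3\eps$.

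Suppose $\|D_k\|_k\le3\eps$. In $D_{k+1}$, the harmonic $\theta=-1$ of $\one_{\theta\in\Z}$ gives the main term. The other harmonics, together with $D_k$ and $\nu_k$, give $D'_{k+1}$. By \eqref{eq:levels}, its weighted norm is at most
\[
CN^{20}\big(\eps^2+\rho\,(e^8\eps)^{1/(2N)}\big)\le e^{-N}\eps .
\]
For $|m|\ge N^{k+1}/2$ the bound improves to $CN^{20}(e^8\eps)^{N/2}\le\eps^3$. This closes the induction.
\end{proof}

\subsection{Forces and stresses}

For $|\xi|\le4$, define the \textbf{ambient velocity} at the vortex $j$ of row $k$ by
\[
W_j(\xi)=\sum_{j'\ne j}S_{j'}(Z_j+\xi-Z_{j'})+\sum_m(A_k+D_k)(m)\,e^{i\theta(Z_j+\xi)} .
\]
Define $F_j$, which is proportional to the force on this vortex, by
\[
\Res(S_j+W_j)^2=-4is_k(1+\gamma_j)F_j .
\]

\begin{lem}\label{lem:force}
We have $\|W(\xi)\|_k\le C$. For $k\ge1$ and $0<|\theta|<\frac12$,
\begin{equation}\label{eq:F}
\hat F=s_k\big(i|\theta|(1-|\theta|)\hat\zeta-(\sgn\theta-2\theta)\hat\gamma\big)+E_k,\qquad
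\|E_k-2s_{k-1}\eps\,\one_{m=-N^{k-1}}\|_k\le CN^{-20}\rho .
\end{equation}
\end{lem}

\begin{proof}
In the first sum put $j'=j-d$, and expand $(2\pi d+\xi+\zeta_j-\zeta_{j-d})^{-1}$ in powers of $\zeta_j-\zeta_{j-d}$. Apart from $\sum_{d\ne0}(1+\gamma_{j-d})/(2\pi d)$, all terms are $O(d^{-2})$ in norm, by \eqref{eq:alg}. For $0<|\theta|<\frac12$,
\[
\sum_{d\ne0}\frac{e^{-2\pi id\theta}}{d}=-i\pi(\sgn\theta-2\theta),\qquad
\sum_{d\ne0}\frac{1-e^{-2\pi id\theta}}{d^2}=2\pi^2|\theta|(1-|\theta|).
\]
So the first sum is bounded in norm. At $\xi=0$ it gives the linear terms in \eqref{eq:F}, with an error $O(N\rho^2)$.

In the second sum, expand $e^{i\theta\zeta_j}$, and use \eqref{eq:alias} and Lemma \ref{lem:waves}. This sum has norm $O(\eps)$. At $\xi=0$ it equals the main term of $D_k$ up to $O(N^{-20}\rho)$. Finally, every term of $F_j-W_j(0)$ contains some $\beta^l$, so this difference has norm $O(N\eps^3)$.
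\end{proof}

Solving $\hat F(m)=0$ for $\hat\zeta(m)$, we find that it is equivalent to
\begin{equation}\label{eq:solve}
\hat\gamma-i\theta\hat\zeta=\frac{|\theta|\hat\gamma+s_k\sgn\theta\,E_k}{1-|\theta|}.
\end{equation}

We turn to long waves. In the rest of this subsection, $k\ge1$ and $|\theta|<\theta_0$. Let $A_k^+=A_k-2s_k\mu_k\one_{\theta\ge\theta_0}$ be the ascending wave above row $k$. Define
\begin{align*}
q_k(m)&=2(D_k*A_k^+)(m),\\
T_k(m)&=iN^{-k}\sum_{j\bmod N^k}e^{-i\theta Z_j}\Res\big[(S_j+W_j)^2(e^{-i\theta\xi}-1)\big],\\
q_k^\circ(m)&=i\eps^2\one_{m=0}-\sum_{k'\ge k}e^{-m(y_k-y_{k'})}T_{k'}(m).
\end{align*}
At the fixed point, $q_k$ will give the long-wave part of $w^2$ above row $k$, and $T_k$ will be its jump across a row on which no force acts. The function $q_k^\circ$ is the value we want for $q_k$.

\begin{lem}\label{lem:stress}
We have $q_k(m)=8\eps\,\mu_k(N^{k-1}+m)+q_k'(m)$, with $\|q_k'\|_k\le\eps^2$. Moreover $\|q_k^\circ\|_k\le2\eps^2$.
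\end{lem}

\begin{proof}
The main term of $D_k$, paired with $-2s_k\mu_k$, gives the first term of $q_k$. Paired with $A_k$, it gives $O(N^{-20}\rho\eps)$. By \eqref{eq:conv} on unit intervals of $\theta$, the pairing of $D_k'$ with $A_k$ and $\nu_k$ is $O(Ne^{-N}\eps\rho)$. The pairing of $D_k'$ with $\one_{\theta\in\Z}$ involves only frequencies $|\theta|\ge\frac12$ of $D_k'$, so it is $O(\eps^3)$.

The double pole of $S_j^2$ contributes $-4\theta N^{-k}\sum_j(1+\gamma_j)^2e^{-i\theta Z_j}$ to $T_k$. All other contributions contain $\theta$ and some $\beta^l$. So $T_k(0)=0$ and, by the long-wave bounds in the definition of $\mathcal K$,
\[
\|T_k\|_k\le C\theta_0N^2\rho^2=C\eps^2/N .
\]
Since $|m|y_k\le1$, the bound on $q_k^\circ$ follows from \eqref{eq:levels}.
\end{proof}

\subsection{The fixed point}

\begin{lem}\label{lem:fixed}
There are data in $\mathcal K$ such that the following hold for all $k\ge1$:
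\begin{align}
\mu_k&=0&&\text{for }0<|\theta|<\theta_0,\label{eq:E1}\\
\hat F&=0&&\text{for }\theta_0\le|\theta|<\tfrac12,\label{eq:E2}\\
D_k+2s_k\mu_k&=0&&\text{for }-\tfrac1{2N}<\theta\le-\theta_0,\label{eq:E3}\\
q_k&=q_k^\circ&&\text{for }|\theta|<\theta_0 .\label{eq:E4}
\end{align}
In addition, for all $k\ge0$,
\begin{equation}\label{eq:E5}
\beta_j^l=(1+\gamma_j)\,\delta^{l-1}\Phi_l(h_j),\qquad
h_j(X):=\operatorname{Re}\int_0^X\frac{is_k\delta\,W_j(\delta X')}{2(1+\gamma_j)}\,dX' .
\end{equation}
\end{lem}

\begin{proof}
Given data in $\mathcal K$, compute $r_k$, $E_k$, $D_k$, $q_k'$, $q_k^\circ$ and the right side of \eqref{eq:E5}, and freeze them. By \eqref{eq:mu}, \eqref{eq:F} and Lemma \ref{lem:stress}, the equations are then linear in the unknowns. We define new data by solving them, one frequency at a time.

\emph{Long waves.} For $0<|\theta|<\theta_0$, put
\[
\hat\gamma(m)=-\tfrac\theta2\big(r_k(m)-\overline{r_k(-m)}\big),\qquad
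\hat\zeta(m)=-\tfrac i2\big(r_k(m)+\overline{r_k(-m)}\big).
\]
This solves \eqref{eq:E1} and is compatible with $\gamma$ being real. Both norms are $O(N\rho^2)$.

\emph{Other waves.} For $\theta_0\le|\theta|<\frac12$, determine $\hat\zeta$ from $\hat\gamma$ by \eqref{eq:E2}. By \eqref{eq:solve}, prescribing $\mu_k(m)$ then determines $\hat\gamma(m)$, with the loss of a factor $1/|\theta|$. Recovering $\hat\zeta$ loses at most one more such factor. We prescribe $\mu_k$ on two disjoint bands.

On the band in \eqref{eq:E3}, $\mu_k$ is given by that equation. There $D_k$, $E_k$ and $r_k$ are $O(N^{-20}\rho)$. So $\hat\gamma$ and $\hat\zeta$ are $O(\theta_0^{-2}N^{-20}\rho)=O(\rho/N^2)$ on this band and its negative.

On the band $|\theta-\frac1N|<\theta_0$, equation \eqref{eq:E4} prescribes
\[
\mu_k(N^{k-1}+m)=\frac{q_k^\circ(m)-q_k'(m)}{8\eps},
\]
which has norm at most $\eps$. As $\|E_k\|_k\le3\eps$, both $\hat\gamma$ and $\hat\zeta$ are $O(N^2\eps)=O(\rho/N)$ on this band and its negative.

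On the negatives of the two bands, $\hat\gamma$ is defined by conjugation. At all remaining frequencies put $\hat\gamma=0$. There $\hat\zeta$ is $O(\theta_0^{-1}N^{-20}\rho)$.

\emph{Multipoles.} By Lemma \ref{lem:force} and Cauchy's estimate, the Taylor coefficient of order $p\ge1$ of $(h_j)_j$ has norm $O(\delta^p)$. So Lemma \ref{lem:core} applies to $h_j$. Since $\Phi_l(\Pi_dh)$ is $N^d$-periodic,
\[
|\Phi_l(h)-\Pi_d\Phi_l(h)|_2\le|\Phi_l(h)-\Phi_l(\Pi_dh)|_2\le C2^l\delta N^{-20d},
\]
and likewise $|\Phi_l(h)|_2\le C2^l\delta$. By \eqref{eq:pars}, the new $\beta^l$ has norm at most $C(2\delta)^l\le\delta^{l/2}$. In row $0$, the function $h_0$ is even in $X_2$ for the sign $+$, and even in $X$ for the sign $-$. By equivariance, the new $\beta^l$ has the required symmetry.

For large $N$, we have defined a map $\mathcal K\to\mathcal K$. It is continuous for the product topology, because all the series defining each coordinate converge uniformly on $\mathcal K$. The Schauder--Tychonoff theorem gives a fixed point.
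\end{proof}

\subsection{Proof of Theorem \ref{thm:block}}

Take the data of Lemma \ref{lem:fixed}.

\emph{The waves are the true ones.} By \eqref{eq:E1}, the cutoff in $A_k$ is inactive, and the series \eqref{eq:w} converges locally uniformly in $0<y<L$ away from the vortices. By \eqref{eq:E1}, \eqref{eq:E3} and the support of $D_k$, the cutoff in $D_{k+1}$ is inactive too. So \eqref{eq:rowwaves} shows that $w=S_j+W_j$ near each vortex. It also shows that between rows $k-1$ and $k$,
\begin{equation}\label{eq:gap}
w=s_{k-1}+\sum_{m<0}D_k(m)e^{i\theta Z}+\sum_{m>0}A_k^+(m)e^{i\theta Z}.
\end{equation}
Both sums contain only frequencies $|\theta|\ge\theta_0$. So for $|\theta|<\theta_0$, the coefficient of $e^{i\theta Z}$ in $w^2$ is $\one_{m=0}+q_k(m)=\one_{m=0}+q_k^\circ(m)$.

\emph{The forces vanish.} Let $k\ge1$ and $|\theta|<\theta_0$. Apply the residue theorem to $w^2e^{-i\theta Z}$, between a circle above row $k$ and a circle below it. This gives
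\[
e^{-m(y_k-y_{k+1})}q_{k+1}^\circ(m)-q_k^\circ(m)=T_k(m)+4s_kN^{-k}\sum_{j\bmod N^k}(1+\gamma_j)e^{-i\theta Z_j}F_j .
\]
By the definition of $q_k^\circ$, the left side equals $T_k(m)$. So the last sum vanishes. Expanding $(1+\gamma_j)e^{-i\theta\zeta_j}$ gives $\|\hat F\one_{|\theta|<\theta_0}\|_{\ell^2}\le CN\rho|F|_2$. Together with \eqref{eq:E2}, this gives $|F|_2\le CN\rho|F|_2$. Hence $F=0$.

\emph{Inserting the cores.} Near the vortex $j$ of row $k$, put $X=(Z-Z_j)/\delta$. Let $\Psi_j$ be given by Lemma \ref{lem:core} for $h_j$, and define
\[
U=2s_k(1+\gamma_j)\delta^{-1}\nabla_X^\perp\Psi_j\qquad(|X|<4).
\]
By \eqref{eq:E5}, its complex velocity equals $w$ for $2<|X|<4$. Outside the cores put $U_1-iU_2=w$ and $P=-\frac12|U|^2$. Inside, use the rescaled pressure of Lemma \ref{lem:core}. Fill the upper half of the strip by the reflection used in \eqref{eq:w}.

Since $F=0$, the pair $(U,P)$ is a smooth steady Euler flow, except in the core of row $0$. For the sign $-$, equivariance gives $a_1=a_2=0$ in that core, and we take $\kappa=0$. For the sign $+$ it gives $a_2=0$, so the force there is $c_*\kappa_*(\Psi_0)^2e_1$ for a constant $c_*$.

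\emph{Bounds.} The discs $|Z-Z_j|\le4$ cover the strip $|\operatorname{Im}Z|\le2$. So Lemmas \ref{lem:force} and \ref{lem:core} bound $U$ and $P$ on this strip, uniformly in $k$. The maximum principle bounds $w$ between the strips. Cauchy's estimate and Lemma \ref{lem:core} then give $|\nabla U|\le C_N/\min(y,L-y)$.

\emph{The limits at the walls.} Let $h_k=2y_k$ for $k\ge1$, and $\tau=\eps^2/2$. On $y=h_k$, formula \eqref{eq:gap} shows that $w$ has real mean and no frequencies $0<|m|<\theta_0N^k$. So $U_2\rightharpoonup0$. For fixed $m\ne0$, the bound $\|q_k^\circ\|_k\le2\eps^2$ forces $q_k^\circ(m)\to0$ as $k\to\infty$, while $q_k^\circ(0)=i\eps^2$. Therefore
\[
w^2=-2(U_2^2+P)-2iU_1U_2\rightharpoonup1+2i\tau .
\]
This gives the limits on the lower circles. The reflection reverses $U_1U_2$ for the sign $+$ and preserves it for the sign $-$, which gives the limits on the upper circles.

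Finally, for the sign $+$, integrate the first component of the momentum equation over $h_k<y<L-h_k$. We obtain $c_*\int\kappa_*(\Psi_0)^2=4\pi\tau$. So $c_*>0$, and $\kappa=\sqrt{c_*}\,\kappa_*(\Psi_0)$ has all the required properties. \qed

\end{document}
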